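# Bishop's volume inequality on Finsler manifolds without S-curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The volume comparison theorem of Shen and Wu–Xin assumes a lower Ricci bound and a bound on the S-curvature. We prove sharp upper volume bounds from the Ricci bound alone. If Ric ≥ n−1, the Busemann–Hausdorff volume is at most that of the unit sphere. If Ric ≥ 0, balls have volume $O(R^{2n-1})$ and Milnor's polynomial growth theorem holds. If Ric ≥ −(n−1), the volume entropy is at most 2(n−1). Complete metrics of constant flag curvature show that the exponents 2n−1 and 2(n−1) are optimal in every dimension.

## 1. Introduction

Throughout, $(M,F)$ is a connected, forward complete Finsler manifold of dimension $n\ge2$. The metric is smooth and strongly convex, but need not be reversible. We write $d$ for the distance, $B^\pm(x,R)$ for forward and backward balls, $\pi:UM\to M$ for the unit tangent bundle, and $\Phi_t$ for the geodesic flow. Ric is the ordinary, unweighted Ricci curvature, evaluated on unit vectors.

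The Busemann–Hausdorff measure $dm=\sigma(x)\,dx$ gives each tangent unit ball the Euclidean volume $\omega_n$. The distortion and the S-curvature are
$$\tau(v)=\log\frac{\sqrt{\det g_{ij}(v)}}{\sigma(\pi v)},\qquad \mathbf S(v)=\frac d{dt}\Big|_{t=0}\tau(\Phi_tv).$$
Let $s_c$ solve $s''+cs=0$, $s(0)=0$, $s'(0)=1$. If $c>0$, put $s_c=0$ beyond $\pi/\sqrt c$. The volume of a ball in the model space is
$$V_c(R)=n\omega_n\int_0^Rs_c(t)^{n-1}dt .$$

### Known results

Shen [Sh] and Wu–Xin [WX, Theorem 6.3] proved that $\mathrm{Ric}\ge(n-1)c$ and $|\mathbf S|\le\Lambda$ on $UM$ imply
$$m(B^+(x,R))\le n\omega_n\int_0^Re^{\Lambda t}s_c(t)^{n-1}dt .\tag{1}$$
Later work changed the form of the extra hypothesis.

- Ohta [Oh] assumes a lower bound on a weighted Ricci curvature, which contains $\mathbf S$ and its derivative. See [CS, CL] for recent versions.
- Wu [Wu] replaces the bound on $\mathbf S$ by finiteness of the uniformity constant, with applications to fundamental groups. This hypothesis makes $\tau$ bounded [Zh, Proposition 2.1].
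- Zhao and Y.-B. Shen [ZS] assume only a Ricci bound, but their comparison density is $e^{-\tau(\Phi_tv)}s_c(t)^{n-1}$. To obtain a volume bound from it one still has to control $\tau$ or $\mathbf S$, as in [LZ].
- For Hilbert geometries, whose flag curvature is −1 in the smooth case, Tholozan [Th] proved that the volume entropy is at most $n-1$.

To my knowledge, no general upper bound for the volume, or for its growth rate, was known under a Ricci bound alone.

### New results

**Theorem A.** Suppose $\mathrm{Ric}\ge(n-1)c$. For all Borel functions $f,h\ge0$ on $M$ and $\psi\ge0$ on $[0,\infty)$,
$$\iint_{M\times M}\psi(d(x,y))f(x)h(y)\,dm(x)\,dm(y)\le\Big(\int_0^\infty\psi\,dV_c\Big)\|f\|_{L^2(m)}\|h\|_{L^2(m)} .$$
The constant is optimal for every $n$, $c$ and $\psi$.

On closed manifolds, both the hypothesis on $\mathbf S$ and the factor $e^{\Lambda t}$ in (1) therefore disappear after averaging over the centre.

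**Theorem B.**

(a) Let $M$ be closed with $\mathrm{Ric}\ge(n-1)c$. Let $R>0$, with $R\le\pi/\sqrt c$ if $c>0$. Then
$$\frac1{m(M)}\int_Mm(B^+(x,R))\,dm(x)\le V_c(R).$$
Equality holds if and only if the flag curvature is identically $c$, $\mathbf S\equiv0$, and the injectivity radius is at least $R$.

(b) If $\mathrm{Ric}\ge n-1$, then
$$m(M)\le\operatorname{vol}(\mathbb S^n).$$
Equality holds if and only if the flag curvature is identically 1, $\mathbf S\equiv0$, and the injectivity radius is $\pi$. Among reversible metrics, equality holds only for the round sphere.

There are also bounds for individual balls.

**Theorem C.** Suppose $\mathrm{Ric}\ge(n-1)c$.

(a) Every Borel set $P$ satisfies $m(P)\le V_c(\operatorname{diam}P)$, where $\operatorname{diam}P=\sup_{P\times P}d$. In particular, if the reversibility $\lambda=\sup F(-v)/F(v)$ is finite, then $m(B^+(x,R))\le V_c((1+\lambda)R)$.

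(b) Let $c\le0$ and $O_x=B^+(x,1)\cap B^-(x,1)$. With no assumption on $\lambda$,
$$m(B^+(x,R))\le\frac{(3n\omega_n)^2}{m(O_x)}\int_0^{R+3}s_c(t)^{2n-2}dt .$$
Thus $m(B^+(x,R))$ is $O(R^{2n-1})$ if $c=0$, and $O(e^{2(n-1)R})$ if $c=-1$.

The integrand in (b) is the square of the Riemannian one. This cannot be improved, even in constant curvature.

**Theorem D.** Let $n\ge2$.

(a) Let $c\in\{0,-1\}$, and let $\varepsilon(R)>0$ tend to 0 as $R\to\infty$. There is a forward and backward complete Finsler metric on $\mathbb R^n$, of constant flag curvature $c$ and Riemannian near the origin $o$, such that for some sequence $R_j\to\infty$
$$m(B^+(o,R_j))\ge\varepsilon(R_j)\int_0^{R_j}s_c(t)^{2n-2}dt .$$

(b) For each $\kappa\in(0,1)$ there is a complete Finsler metric on $\mathbb R^n$, with flag curvature −1 and finite reversibility, such that
$$\liminf_{R\to\infty}R^{-1}\log m(B^+(o,R))\ge2\kappa(n-1).$$

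So the largest possible volume entropy $\limsup R^{-1}\log m(B^+(x,R))$ under $\mathrm{Ric}\ge-(n-1)$ is exactly $2(n-1)$. This is twice the maximum for Riemannian or Hilbert geometries.

Nevertheless, the theorems of Milnor [Mi] and Anderson [An] hold in their Riemannian form.

**Corollary E.**

(a) If $\mathrm{Ric}\ge0$, every finitely generated subgroup of $\pi_1(M)$ has polynomial growth of degree at most $n$. Here $M$ may be noncompact and $\lambda$ may be infinite.

(b) Fix $n$, $c$, $D$ and $v_0>0$. Closed reversible Finsler $n$-manifolds with $\mathrm{Ric}\ge(n-1)c$, diameter at most $D$ and $m(M)\ge v_0$ have only finitely many fundamental groups up to isomorphism.

**Scope.** For reversible metrics, the Holmes–Thompson measure is at most $m$ by the Blaschke–Santaló inequality (see [Du]), so the upper bounds apply to it too. Theorem D shows that the monotonicity of $m(B^+(x,R))/V_c(R)$ fails without a further hypothesis. I do not know whether the entropy bound can be lowered to $n-1$ for reversible metrics.

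**Method.** We integrate over both endpoints of a geodesic. The distortion then appears once at each end, and the Cauchy–Schwarz inequality removes it exactly. Using the invariance of Liouville measure in volume estimates goes back to Berger and Croke [Cr]; for Finsler versions see [Du, KY, YZ]. The examples are built by prescribing their geodesics, in the spirit of Bryant [Br]. Other rotationally symmetric metrics of constant flag curvature appear in [MZ].

## 2. Proof of Theorem A

Put $w=e^{-\tau}$. The fundamental tensor induces on $U_xM$ the area measure
$$dA_x=\sqrt{\det g(v)}\;\iota_v(dv^1\wedge\dots\wedge dv^n).$$
Define a measure on $UM$ by
$$d\mu=w^{-1}\,dA_x\,dm(x)=\det g(v)\;\iota_v(dv^1\wedge\dots\wedge dv^n)\,dx .$$
The Legendre map is homogeneous of degree one and has fibre derivative $g(v)$. Hence $\mu$ is the pullback of the Liouville measure of the unit cotangent bundle. For $t\ge0$, the map $\Phi_t$ is therefore a $\mu$-preserving diffeomorphism onto an open subset of $UM$. So
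$$\int u\circ\Phi_t\,d\mu\le\int u\,d\mu\qquad\text{for all }u\ge0,\tag{2}$$
with equality when $M$ is closed.

By the definition of $m$,
$$\int_{U_xM}w\,dA_x=\sigma(x)\,n\operatorname{Leb}\{v\in T_xM:F(v)<1\}=n\omega_n .$$
Consequently
$$\int_{UM}(f\circ\pi)^2w^2\,d\mu=n\omega_n\int_Mf^2\,dm.\tag{3}$$

Let $i(v)$ be the cut time of $v\in UM$, and let $\gamma(t)=\pi\Phi_tv$. Work in a parallel $g_{\dot\gamma}$-orthonormal frame normal to $\gamma$. Let $\mathcal R$ be the Jacobi operator, and let $Y$ solve $Y''+\mathcal RY=0$, $Y(0)=0$, $Y'(0)=I$. Put $J(t,v)=\det Y(t)$.

For $0<t<i(v)$, the matrix $H=Y'Y^{-1}$ is symmetric and satisfies
$$H'+H^2+\mathcal R=0,\qquad \operatorname{tr}H=(\log J)'.\tag{4}$$
Since $\operatorname{tr}H^2\ge(\operatorname{tr}H)^2/(n-1)$, the function $y=J^{1/(n-1)}$ satisfies $y''+cy\le0$, $y(0)=0$, $y'(0)=1$. Sturm comparison gives the usual bound
$$J(t,v)\le s_c(t)^{n-1}\qquad(0<t<i(v)).\tag{5}$$

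The map $(t,v)\mapsto\exp_x(tv)$ sends $\{0<t<i(v)\}$ diffeomorphically onto a set of full measure in $M$ (see [BCS, Chapter 8] and [WX, §6]). Its differential sends $\partial_t$ to $\dot\gamma(t)$, and a $g_v$-orthonormal basis of $T_v(U_xM)$ to the columns of $Y(t)$. So it pulls $m$ back to $w(\Phi_tv)J(t,v)\,dt\,dA_x(v)$.

Write $\hat f=(f\circ\pi)w$ and $\hat h=(h\circ\pi)w$. Since $dA_x\,dm=w\,d\mu$, we obtain
$$\iint\psi(d(x,y))f(x)h(y)\,dm\,dm=\int_0^\infty\psi(t)\int_{\{i>t\}}J(t,v)\,\hat f(v)\,\hat h(\Phi_tv)\,d\mu(v)\,dt.\tag{6}$$
By (5), Cauchy–Schwarz, (2) and (3), the inner integral is at most
$$s_c(t)^{n-1}\|\hat f\|_{L^2(\mu)}\|\hat h\|_{L^2(\mu)}=n\omega_ns_c(t)^{n-1}\|f\|_{L^2(m)}\|h\|_{L^2(m)}.$$
This proves the inequality.

For optimality, take $f=h=1$. If $c>0$, use the round sphere. If $c\le0$, use closed Riemannian space forms with injectivity radii tending to infinity. These exist as finite covers of a fixed one, by residual finiteness. ∎

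## 3. Consequences

**Proof of Theorem B.** Take $f=h=1$ and $\psi=1_{[0,R)}$ in (6). Using (2), (3), (5) and the identity $2ab=a^2+b^2-(a-b)^2$, we get the stronger inequality
$$\int_Mm(B^+(x,R))\,dm\le V_c(R)\,m(M)-\frac12\int_0^Rs_c(t)^{n-1}\|w\circ\Phi_t-w\|^2_{L^2(\mu)}\,dt .$$

Suppose equality holds in (a). Then $w$ is invariant under the flow, so $\mathbf S\equiv0$. Since $w>0$, we also have $1_{\{i>t\}}J=s_c^{n-1}$ almost everywhere on $(0,R)\times UM$. Thus the closed set
$$\{i\ge R\}=\{v:d(\pi v,\pi\Phi_Rv)=R\}$$
has full measure, so it equals $UM$. By continuity $J=s_c^{n-1}$ for all $t<R$. The trace of (4) now reads
$$\Big(\operatorname{tr}H^2-\frac{(\operatorname{tr}H)^2}{n-1}\Big)+\big(\mathrm{Ric}-(n-1)c\big)=0 .$$
Both terms are nonnegative, so $H=(s_c'/s_c)I$. Then (4) gives $\mathcal R=cI$. The converse follows directly from (6) and (3).

For (b), $M$ is compact and $i\le\pi$ by Bonnet–Myers. Hence $m(B^+(x,\pi))=m(M)$ for all $x$, and we apply (a) with $R=\pi$. The last assertion follows from a theorem of Kim and Yim [KY] (see also [YH, Theorem A]): a complete reversible Finsler manifold with $\mathrm{Ric}\ge n-1$, $\mathbf S\equiv0$ and diameter $\pi$ is the round sphere. ∎

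Nonreversible equality cases in (b) do exist, for example Katok's Randers spheres [YH, Proposition 2.5].

**Proof of Theorem C.** Suppose $0\le D_1\le d(y,z)\le D_2$ for all $y\in P$ and $z\in Q$. Apply Theorem A to the indicator functions of $P$, $Q$ and $[D_1,D_2]$. This gives
$$m(P)\,m(Q)\le\big(V_c(D_2)-V_c(D_1)\big)^2\tag{7}$$
for sets of finite measure, and in general by exhaustion. Part (a) is the case $P=Q$, $D_1=0$, together with $\operatorname{diam}B^+(x,R)\le(1+\lambda)R$.

For (b), let $Q_j=\{j\le d(x,\cdot)<j+1\}$. If $y\in O_x$ and $z\in Q_j$, then $j-1\le d(y,z)\le j+2$. Since $s_c$ is increasing, (7) gives
$$m(O_x)\,m(Q_j)\le(3n\omega_n)^2s_c(j+2)^{2n-2}\le(3n\omega_n)^2\int_{j+2}^{j+3}s_c^{2n-2}\,dt .$$
Sum over the integers $0\le j<R$. ∎

**Proof of Corollary E.** The universal cover $\tilde M$ is forward complete and has the same Ricci bound. Fix $x\in\tilde M$.

(a) Choose a finite symmetric generating set, and let $a$ be the maximum of $d(x,\gamma x)$ over the generators. Choose an open neighbourhood $O\subset O_x$ of $x$ whose translates are disjoint. If $\gamma$ has word length at most $j$, so does $\gamma^{-1}$. Hence both $d(x,\gamma x)$ and $d(\gamma x,x)$ are at most $ja$. The union of the corresponding sets $\gamma O$ thus has diameter at most $2ja+2$. By Theorem C(a), the number of such $\gamma$ is at most $\omega_n(2ja+2)^n/m(O)$.

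(b) The translates of $B=B^+(x,2D)$ cover $\tilde M$. By Macbeath's theorem [BH, I.8.10–8.11], $\pi_1(M)$ has a presentation with generating set $\mathcal G=\{\gamma:\gamma B\cap B\ne\emptyset\}$ and relators of length three. Take a Borel fundamental domain in the closed ball of radius $D$ about $x$. Its translates by $\mathcal G$ lie in $B^+(x,5D)$. Theorem C(a) gives $|\mathcal G|\le V_c(10D)/v_0$. There are only finitely many such presentations. ∎

## 4. Proof of Theorem D

Fix $c\in\{0,-1\}$. Call a smooth nondecreasing function $k:\mathbb R\to[0,\infty)$ *admissible* if:

1. $k=0$ on $(-\infty,1]$, and $1+ck^2>0$;
2. the function $L(b)=\dfrac{b^2+k(b)^2}{b\,(1+ck(b)^2)}$ has $L'>0$ for $b>0$;
3. $\displaystyle\int_1^\infty\frac{db}{b+k(b)}=\infty$.

From each admissible $k$ we construct an $O(n)$-invariant metric of flag curvature $c$. Its nonradial geodesics will be labelled by $b$, with arclength $t$ and angular momentum $L(b)$. The choice $k\equiv0$ gives the Riemannian model.

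### Step 1. Identities

On the $(t,b)$-plane put
$$S=s_c(t),\quad C=s_c'(t),\quad T=S/C,\quad E=1-cb^2,\quad N=b^2C^2+S^2=b^2+ES^2 .$$
Here $C'=-cS$ and $C^2+cS^2=1$. Reading $k/b$ as 0 for $b\le1$, define
$$\alpha=bC-\frac kbS,\qquad\beta=E(S+kC),\qquad W=\alpha\,\partial_t-\beta\,\partial_b,\qquad\eta=\beta\,dt+\alpha\,db .$$
Thus $\eta(W)=0$. On $\Pi=\{b>0\}$ put
$$\varphi=\arctan\frac Tb,\qquad\theta=\varphi+\int_0^b\frac{k(u)\,du}{u^2+k(u)^2},\qquad q=\frac{S-kC}{(1+ck^2)N}.$$
Then $d\varphi=(b\,dt-SC\,db)/N$, $\sin\varphi=S/\sqrt N$, and $\theta_t=b/N>0$. We claim that
$$dt-L\,d\theta=q\,\eta,\tag{8}$$
$$WN=-2EkCN/b\le0,\tag{9}$$
$$W\theta_t=-E(1+ck^2)\,q,\tag{10}$$
$$\operatorname{div}W=W\log\sqrt{EN}-Ek'C.\tag{11}$$

The $dt$ and $db$ components of (8) are, respectively, the identities
$$(1+ck^2)N-(b^2+k^2)=E(S^2-k^2C^2),$$
$$(b^2+k^2)SC-kN=(S-kC)(b^2C-kS).$$
Formula (9) follows from $N_t=2ESC$ and $N_b=2bC^2$. It gives $W(b/N)=(-\beta+2EkC)/N$, which is (10). Finally, both sides of (11) equal $cbS+2cbkC-kC/b-Ek'C$.

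### Step 2. The orbits of $W$

**Lemma.** Every orbit of $W$ in $\Pi$ is an arc running in finite time from a point $(-\rho,0)$ to a point $(r,0)$, with $\rho,r>0$. Along it, $b$ first increases and then decreases. Every $r>0$ occurs, and $r\mapsto\rho(r)$ is an increasing diffeomorphism of $(0,\infty)$.

*Proof.* Put $G=T+k$, so that $Wb=-ECG$. Where $G=0$ in $\Pi$, we have $\alpha=C(b^2+k^2)/b>0$ and $WG=\alpha/C^2>0$. Hence an orbit crosses $\{G=0\}$ at most once, from $G<0$ to $G>0$. The only zero of $W$ in $\overline\Pi$ is the origin. No other orbit accumulates there, because $N$ is a first integral on $\{N<1\}$.

*A half-orbit on which $b$ is bounded reaches the axis $b=0$ in finite time.* For bounded $b$ and large $|t|$, the quantity
$$\Big|\frac{dt}{db}\Big|=\frac{|b-kT/b|}{E\,|T+k|}$$
is bounded. As $b$ has at most two monotone pieces, $t$ is bounded too. If the half-orbit stayed in $\Pi$ forever, its limit set would be a nonempty invariant subset of a line $b=\text{const}$, avoiding the origin. This is impossible: $W$ is tangent to such a line at only one point, and vanishes only at the origin.

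*On the backward orbit of $(r,0)$, with $r>0$, the coordinate $b$ is bounded.* Otherwise $G>0$ throughout, and $t$ is a function of $b\in(0,\infty)$.

- If $c=0$, then $d\varphi/db=-1/(t+k)<0$. So $t\le Ab$ for $b\ge1$, with some constant $A\ge1$. Hence $\pi\ge\int_1^\infty db/(Ab+k)$, contradicting condition 3.
- If $c=-1$, then $0<T+k<T+1<2e^{2t}$. For $b\ge2$ this gives
$$\frac{d}{db}e^{2t}\le-\frac{b-1/b}{1+b^2}.$$
Integrating contradicts $e^{2t}>0$.

So this orbit starts at a point of the axis where $W$ points into $\Pi$, that is, at $(-\rho(r),0)$ with $\rho(r)>0$. By transversality, $\rho$ is smooth with nonzero derivative. By (9), $\rho(r)\ge r$, with equality for small $r$. Thus $\rho$ is an increasing diffeomorphism of $(0,\infty)$.

Finally, every orbit has a half on which $b$ is bounded. It therefore meets the axis and is one of these arcs. ∎

Regard $r$ as a function on $\overline\Pi\setminus\{0\}$, constant along the arcs. It is a smooth submersion, so $dr=\nu\eta$ with $\nu$ nowhere zero. On the positive $t$-axis $\nu=1/S$, so $\nu>0$ everywhere. Put $p=q/\nu$. Then (8) becomes
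$$dt=p\,dr+L\,d\theta.\tag{12}$$
On the axis $p\,dr=q\eta=dt$. So $p=1$ at the right end of an arc, and $p=-\rho'(r)$ at its left end.

Since $\nu\eta$ is closed, $\operatorname{div}(\nu W)=0$. By (11),
$$W\log\big(\nu\sqrt{EN}\big)=Ek'C\ge0.\tag{13}$$
At both ends of an arc, $|p|=1/(\nu\sqrt{EN})$. Therefore
$$\rho'(r)\ge1.\tag{14}$$

### Step 3. The metric

Differentiating (12) gives $dp\wedge dr+dL\wedge d\theta=0$. Evaluating on $(W,\partial_t)$, we get $(Wp)\,r_t+(WL)\,\theta_t=0$. Since $r_t=\nu\beta$ and $WL=-L'\beta$,
$$Wp=L'\theta_t/\nu>0 .$$
This holds where $\beta\neq0$, hence on all of $\Pi$ by continuity. So $(r,p)$ maps $\Pi$ diffeomorphically onto $\{r>0,\ -\rho'(r)<p<1\}$.

Write $L=\ell(r,p)$ in these coordinates. Then $\ell_p=WL/Wp=-r_t/\theta_t$, and (12) gives $\ell-p\ell_p=1/\theta_t$. Apply $W$, use (10), and cancel $p$, which is nonzero on a dense set. This gives $-\ell_{pp}Wp=E(1+ck^2)\nu/\theta_t^2$, or equivalently
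$$-\theta_t\,\ell_{pp}\,(Wp)^2=E(1+ck^2)L'=:\Delta(b)>0.\tag{15}$$
In particular $\ell_{pp}<0$.

Use polar coordinates $x=(r,\omega)\in(0,\infty)\times\mathbb S^{n-1}$ on $\mathbb R^n\setminus\{o\}$. Let $\Sigma_x\subset T_x^*\mathbb R^n$ be the closure of
$$\{p\,dr+\zeta:\ \zeta\in T_\omega^*\mathbb S^{n-1},\ |\zeta|=\ell(r,p)\}.$$
This hypersurface of revolution encloses 0. Away from its two poles, it is smooth and has positive definite second fundamental form.

Near the poles we use the end portions of the arc, where $b<1$. There $L=b$, and both $N$ and $\nu\sqrt{EN}$ are constant along the arc, by (9) and (13). Since $p=S/(\nu N)$ and $ES^2=N-b^2$, these portions of $\Sigma_x$ lie on the ellipsoids
$$p^2+\frac{|\zeta|^2}{s_c(r)^2}=1\qquad\text{and}\qquad\frac{p^2}{\rho'(r)^2}+\frac{|\zeta|^2}{s_c(\rho(r))^2}=1 .$$
So $\Sigma_x$ is smooth and strongly convex at the poles as well, and it depends smoothly on $x$. Let $F$ be the Finsler metric with unit cospheres $\Sigma_x$.

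If $s_c(r)<1$, the whole arc lies in $\{b<1\}$, and $F^2=dr^2+s_c(r)^2g_{\mathbb S^{n-1}}$. Hence $F$ extends smoothly over $o$.

By (14), the convex body bounded by $\Sigma_x$ contains $\pm dr$. So $|dr(v)|\le F(v)$ for all $v$. Also $F(\partial_r)=\max p=1$. Therefore $d(o,x)=r\le d(x,o)$, and $F$ is forward and backward complete.

### Step 4. The flag curvature is $c$

Fix a 2-plane $P$ through $o$, with polar angle $\vartheta$. The orthogonal reflection fixing $P$ is an isometry, and its fixed set in the cotangent bundle is $T^*P$. So the cogeodesic flow preserves $T^*P$. On $\Sigma\cap T^*P$ it is the Reeb flow of the tautological form.

The part of $\Sigma\cap T^*P$ with positive angular momentum has coordinates $(t,b,\chi)$. They describe the covector $p\,dr+L\,d\vartheta$ at the point with radius $r(t,b)$ and angle $\vartheta=\theta(t,b)+\chi$. By (12), the tautological form is $dt+L(b)\,d\chi$, whose Reeb field is $\partial_t$. Therefore
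$$\gamma(t)=\big(r(t,b),\ \theta(t,b)+\chi\big)$$
is a unit speed geodesic. Its velocity and momentum are
$$v=\theta_t(-\ell_p\partial_r+\partial_\vartheta),\qquad\xi=p\,dr+L\,d\vartheta .$$
Up to the action of $O(n)$, every nonradial unit vector arises in this way.

Now vary $\xi$ inside $\Sigma_x$, with derivative $\xi'$. Let $v'$ be the derivative of the Legendre dual unit vector. Then $\xi'=g_v(v',\cdot)$ and $g_v(v',v)=0$. So $X=v'/\sqrt{\xi'(v')}$ is a unit normal to $\gamma$, and for every vector $Z$,
$$g_v(X,Z)=\xi'(Z)/\sqrt{\xi'(v')} .$$
We use two kinds of variation.

*Inside $P$.* Move $(p,L)$ along $W$, keeping the base point fixed. Then $\xi'=(Wp)(dr+\ell_p\,d\vartheta)$, and $\xi'(v')=\Delta(b)$ by (15). Call the resulting normal $X_1$. For the rotational Killing field $Z_1=\partial_\vartheta$,
$$y_1:=g_v(X_1,Z_1)=\frac{WL}{\sqrt\Delta}=-\frac{L'E}{\sqrt\Delta}\,(S+kC).$$

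*Transverse to $P$.* Let $e_2,\dots,e_{n-1}$ be an orthonormal basis of $P^\perp$, regarded as vectors tangent to $\mathbb S^{n-1}$. Rotating $\zeta$ towards $e_j$ gives $\xi'=Le_j^\flat$ and $v'=\theta_te_j$. Hence $\xi'(v')=Lb/N$. Call the resulting normal $X_j$. Since $\vartheta-\varphi$ is constant along $\gamma$, some rotational Killing field $Z_j$ equals $\sin\varphi\;e_j$ along $\gamma$. Then
$$y_j:=g_v(X_j,Z_j)=\frac{L\sin\varphi}{\sqrt{Lb/N}}=\sqrt{L/b}\;S .$$

The reflections $e_j\mapsto-e_j$ are isometries fixing $\gamma$ pointwise. The lines $\mathbb RX_1,\dots,\mathbb RX_{n-1}$ are their distinct joint eigenspaces in the normal space. So each $X_j$ is parallel, and $\mathcal RX_j=K_jX_j$ for some function $K_j(t)$.

Killing fields restrict to Jacobi fields, so $y_j''+K_jy_j=0$. On the other hand, $b$ is constant along $\gamma$, so the formulas above give $y_j''+cy_j=0$. Each $y_j$ has at most one zero. Hence $K_j=c$ for all $j$. By continuity, the flag curvature is $c$ in the radial directions too.

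### Step 5. Volume

Let $b_r$ be the value of $b$ at the unique point of the arc labelled $r$ where $p=0$. The body bounded by $\Sigma_x$ contains $\pm dr$ and the disc $\{p=0,\ |\zeta|\le L(b_r)\}$. So the unit ball of $F$ lies in the product of $[-1,1]$ with a ball of radius $1/L(b_r)$ in $T_\omega\mathbb S^{n-1}$. Therefore
$$m(B^+(o,R))\ge a_n\int_0^RL(b_r)^{n-1}dr,\qquad a_n=\frac{n\omega_n^2}{2\omega_{n-1}}.\tag{16}$$
At $p=0$ we have $T=k$, and hence $N=(b^2+k^2)/(1+ck^2)=bL(b)$. By (9),
$$b_rL(b_r)\ge s_c(r)^2.\tag{17}$$

Suppose that $b_*L(b_*)\ge s_c(R)^2$ for some $b_*>0$, and let $r\le R$. If $b_r\le b_*$, then (17) gives $L(b_r)\ge s_c(r)^2/b_*$. If $b_r>b_*$, the same bound holds because $L$ is increasing. Thus
$$b_*L(b_*)\ge s_c(R)^2\quad\Longrightarrow\quad m(B^+(o,R))\ge a_nb_*^{1-n}\int_0^Rs_c^{2n-2}\,dt.\tag{18}$$

### Step 6. The choice of $k$

If $c=-1$, every smooth nondecreasing $k$ with values in $[0,1)$ that vanishes on $(-\infty,1]$ is admissible. Indeed $L=(b+k^2/b)/(1-k^2)$, and $(b+k^2/b)'\ge1-k^2/b^2>0$. In this case put $z=k$.

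If $c=0$, take $k=\sqrt b\,z(b)$, with $z$ smooth, nondecreasing and zero on $(-\infty,1]$. Then $L=b+z^2$, so only condition 3 needs attention.

**Proof of (a).** We define $z$ inductively, starting from $u_1=1$. Suppose $z$ is defined up to $u_j$.

- Choose $R_j\ge j$ with $\varepsilon(R_j)\le a_n(u_j+1)^{1-n}$.
- Raise $z$ smoothly inside $(u_j,u_j+1)$ until $L(u_j+1)\ge s_c(R_j)^2$. If $c=0$ this means taking $z$ large. If $c=-1$ it means taking $z$ close to 1.
- Keep $z$ constant up to a point $u_{j+1}$ so large that $\int_{u_j+1}^{u_{j+1}}db/(b+k)\ge1$.

The resulting $k$ is admissible, and (18) with $b_*=u_j+1$ proves (a).

**Proof of (b).** Take $c=-1$ and $k=\kappa$ for $b\ge2$. By (17), $b_r>2$ for large $r$.

Follow the arc forward from the point $p=0$, where $t=\operatorname{artanh}\kappa$. While $b\ge2$ we have $T\ge\kappa$, and so $-dt/db\le1/(2\kappa b)$. When the arc reaches $b=2$, it therefore has $t\le\operatorname{artanh}\kappa+(\log b_r)/(2\kappa)$. At that point (9) gives $\sinh^2r\le N\le5\cosh^2t$. Hence
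$$L(b_r)\ge b_r\ge\text{const}\cdot e^{2\kappa r},$$
and (16) gives the stated growth.

It remains to bound the reversibility. We have $N\ge\sinh^2r$ on the whole arc. So for large $r$, $|T|\ge(1+\kappa)/2$ wherever $b\le2$. Integrating (13) over the two branches of the arc gives
$$\log\rho'(r)=\int\frac{k'(b)\,|db|}{|T+k|}\le\frac{4\kappa}{1-\kappa}.$$
Thus $\rho'$ is bounded on $(0,\infty)$.

By concavity and (14), $\ell(r,p)\le(1+|p|)\,\ell(r,0)$. The body bounded by $\Sigma_x$ therefore contains the centrally symmetric set $\{|p|+|\zeta|/\ell(r,0)\le1\}$ and lies in its dilate by the factor $1+2\rho'(r)$. Hence $\lambda\le1+2\sup\rho'<\infty$. ∎
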